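# Strong solutions and Rice's criterion in nonassociative plasticity at finite strains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study three-dimensional quasistatic finite-strain elastoplasticity with a nonassociative flow rule and with no mollification, gradient term, or viscosity. At a nondegenerate interior point of first yield, we prove that Rice's ellipticity condition is the threshold for classical solvability. If it holds, the evolution continues for a positive time as a unique Lipschitz solution, even without hardening, and the plastic zone nucleates as an explicit ellipsoid. If it strictly fails, no continuation with a regular elastic-plastic interface exists. For large hardening, we also obtain strong solutions on the whole time interval, under loading histories which may include unloading.

## 1. Introduction

An elastoplastic body at finite strains is described by two fields on its reference configuration $\Omega\subset\mathbb R^3$, the *deformation* $y$ and the *plastic strain* $P$. The multiplicative decomposition of $F=\nabla y$ leads to the energy density
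$$W(F,P)=W_e(FP^{-1})+W_p(P).\tag{1.1}$$
The stress $\Pi=\partial_FW$ balances the applied forces, and $N=-\partial_PW$ drives the *flow rule*
$$\dot P=\zeta\,\partial_Ng(P,N),\qquad \zeta\ge0,\qquad f(P,N)\le0,\qquad \zeta f(P,N)=0.\tag{1.2}$$

In the *associative* case $f=g$, existence has been obtained by adding a gradient of $P$ to the energy [17, 19] or by requiring $P$ to be compatible [16]. For local results in a viscous model, see [20].

Soils and rocks call for the *nonassociative* case $f\neq g$. At small strains, existence is proved in [3, 10] after mollifying the stress in the constraint. At finite strains, Stefanelli and Vikelis [25] obtain measure-valued solutions by combining a gradient term, a space-time mollification, and polynomial growth of $W_e$. They report that no existence result without mollification is known, even at small strains, and they regard the strong solvability of the original system as out of reach.

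Mechanics suggests what to expect. According to Rudnicki and Rice [24, 22], the model should break down when the elastoplastic acoustic tensor becomes singular. This criterion comes from a linear analysis of the rate problem at a given state [4, 5]. Elastic unloading makes that problem nonlinear. It is taken into account for planar bands in [23], while general uniqueness criteria [15, 21] require stronger positivity conditions. These works do not construct evolutions.

This paper treats the original system, with no regularization and no growth assumption. Our main result, Theorem 4.2, makes Rice's criterion rigorous at the onset of yielding. It gives existence, uniqueness, and the shape of the plastic zone when the criterion holds, and it excludes regular solutions when the criterion strictly fails. No hardening and no closeness of $g$ to $f$ is required. Theorem 4.3 gives global strong solutions for large hardening. To our knowledge, these are the first existence results for the unregularized nonassociative system at finite strains.

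The proof of Theorem 4.2 rests on one observation. Once equilibrium is solved, the yield function responds to the plastic multiplier through an operator of order zero whose principal symbol is real and even, *whether or not* $f=g$. This operator is therefore self-adjoint up to a smoothing term, and Rice's condition is exactly the positivity of its symbol. At leading order one finds a nonlocal obstacle problem, which is solved by an ellipsoid. This step is related to Eshelby's theorem [9], and is an order-zero analogue of the ellipsoid law for anisotropic Riesz energies [18, 11]. We borrow the use of one-dimensional projections from [7].

Our results have limits. Theorem 4.2 is local in time after first yield. It covers neither first yield at the boundary nor the borderline case of the criterion, and its negative part concerns regular solutions only. Theorem 4.3 asserts no uniqueness.

Sections 2 and 3 introduce the notation and the model, and Section 4 states the results. The linear theory is developed in Section 5. Theorem 4.2 is proved in Sections 6 and 7, and Theorem 4.3 in Section 8. A transmission estimate is deferred to the Appendix.

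## 2. Notation

### 2.1. Tensors and function spaces

We write $A:B$ for the contraction of 2-tensors, $r_\pm=\max\{\pm r,0\}$, and $\mathcal B_r$ for the ball of radius $r$ centered at $0$. The norm of $L^r$ is $\|\cdot\|_r$ and the product of $L^2$ is $\langle\cdot,\cdot\rangle$. Functions defined on a subset are extended by zero unless otherwise stated. We often use that $W^{1,4}$ is an algebra of Hölder continuous functions in three dimensions.

### 2.2. Constants

The positive constants $c$ and $C$ may differ at each occurrence. They never depend on the final time $\tau$ or on the element chosen in a fixed-point set.

## 3. Constitutive model

### 3.1. Energy and flow rule

Let $W_e,W_p$ be smooth on ${\rm GL}^+(3)$. Let $f$ be continuous, and let $f,g$ be smooth near $\{f=0\}$. If ${\rm tr}(\partial_Ng\,P^{-1})=0$, as in isochoric plasticity, then (1.2) preserves $\det P=1$. We denote the state by $Z=(F,P)$ and set
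$$d(Z)=-f(P,N(Z)),\qquad G(Z)=\partial_Ng(P,N(Z)).$$
Near $\{d=0\}$ we define
$$\mathbb A=\partial_F\Pi,\qquad B=-\partial_P\Pi\,G,\qquad Q=-\partial_Fd,\qquad H=\partial_Pd:G,$$
so that $\dot\Pi=\mathbb A\dot F-\zeta B$ and $\dot d=H\zeta-Q:\dot F$. In the associative case $B=Q$.

### 3.2. Rice's condition

During plastic loading the tangent tensor is $\mathbb A^{ep}=\mathbb A-B\otimes Q/H$. Let $A(\xi)\eta=\mathbb A(\eta\otimes\xi)\xi$ be the elastic acoustic tensor, which is symmetric, and define $A^{ep}(\xi)$ in the same way. We set
$$m(Z;\xi)=H-Q\xi\cdot A(\xi)^{-1}B\xi=H\,\frac{\det A^{ep}(\xi)}{\det A(\xi)}.\tag{3.1}$$
*Rice's condition* is $m(Z;\xi)>0$ for all $\xi\in\mathbb S^2$. Note that $m$ is even and $0$-homogeneous in $\xi$, and is unchanged if $B$ and $Q$ are exchanged.

### 3.3. An example

Take $W_p=0$ and an isotropic $W_e$, stress-free at $I$, with shear modulus $\mu$ and Poisson ratio $\nu$. Consider the Drucker–Prager law
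$$f=|{\rm dev}(NP^\top)|+\beta\,{\rm tr}(NP^\top)-r_y,\qquad g=|{\rm dev}(NP^\top)|.$$
In uniaxial compression along $e_3$, as $r_y\to0$, the function $m$ converges to
$$2\mu\Big(\frac13+\sqrt{\frac23}\,\chi+\frac{\chi^2-\beta(1+\nu)\chi}{1-\nu}\Big),\qquad \chi=\frac{1-3\xi_3^2}{\sqrt6}.$$
This is positive for $\nu=1/4$ and $0\le\beta\le1/2$. Rice's condition thus covers nonassociative *perfect* plasticity, for which $\mathbb A^{ep}$ is indefinite.

## 4. Quasistatic evolution and main results

Let $\Omega$ be bounded, connected, and smooth. We split $\partial\Omega$ into disjoint closed parts $\Gamma_D\neq\emptyset$ and $\Gamma_N$. With $Z=(\nabla y,P)$, the system reads
$$-{\rm div}\,\Pi(Z)=b\ \text{ in }\Omega,\qquad \Pi(Z)n=b_N\ \text{ on }\Gamma_N,\qquad y=y_D\ \text{ on }\Gamma_D,\tag{4.1}$$
$$\dot P=\zeta G(Z),\qquad\zeta\ge0,\qquad d(Z)\ge0,\qquad\zeta\,d(Z)=0,\tag{4.2}$$
together with $(y,P)(0)=(y_0,P_0)$. Up to the slightly more general boundary datum, this is system (4.1)–(4.5) of [25], with the flow rule in complementarity form.

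### 4.1. Assumptions

**(A1) Stable elastic branch.** The field $P_0$ is smooth. There is $y^e\in C^\infty(\overline\Omega\times[0,T])$ with $y^e(0)=y_0$ and $\det\nabla y^e>0$ such that $Z^e=(F^e,P_0)=(\nabla y^e,P_0)$ solves (4.1) for all $t\in[0,T]$ and
$$\int_\Omega\mathbb A(Z^e)\nabla u:\nabla u\,{\rm d}x\ge c\|u\|_{H^1}^2\qquad\text{whenever }u=0\text{ on }\Gamma_D .$$
The branch $Z^e$ need not respect the yield condition, and its strains need not be small.

**(A2) Nondegenerate first yield.** There is $(x_0,t_0)\in\Omega\times(0,T)$ such that $d^e=d(Z^e)$ vanishes at $(x_0,t_0)$ and is positive elsewhere in $\overline\Omega\times[0,t_0]$. At that point, $a:=-\dot d^e>0$, the tensor $K:=\frac12\nabla^2d^e$ is positive definite, and $H(Z_0)>0$, where $Z_0=Z^e(x_0,t_0)$.

### 4.2. Main results

**Definition 4.1.** A *strong solution* on $[0,T']$ is a triple $(y,P,\zeta)$ with $y\in C([0,T'];C^1(\overline\Omega))$, $P$ continuous, $\zeta$ integrable, and $\det\nabla y>0$, which attains the initial data, solves (4.1) weakly at all times, and solves (4.2) almost everywhere. We set
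$$\Lambda(x,t)=\int_0^t\zeta(x,t')\,{\rm d}t',\qquad E(t)=\{\Lambda(\cdot,t)>0\}.$$
Under (A2), the solution is *regular* if $\Lambda$ is continuous, $\zeta$ lies between two positive constants a.e. in $\{\Lambda>0\}$, and the following holds for $t>t_0$. The *plastic zone* $E(t)\Subset\Omega$ is a nonempty open set of class $C^1$, the fields $Z(\cdot,t)$ and $\Lambda(\cdot,t)$ are $C^1$ up to $\partial E(t)$ from both sides, and the inner limit of $\nabla\Lambda$ on $\partial E(t)$ does not vanish.

**Theorem 4.2 (Rice's criterion).** *Assume (A1)–(A2) and let $m=m(Z_0;\cdot)$. If $m>0$ on $\mathbb S^2$, there is $\tau>0$ such that:*

1. *There exists a regular solution on $[0,t_0+\tau]$, with $\nabla y$ and $P$ Lipschitz continuous in space and time.*
2. *It is the only strong solution with $\zeta\in L^\infty$ and $P\in L^\infty(0,t_0+\tau;C^{3/4}(\overline\Omega))$. In this class, unloading is allowed and the plastic zone is arbitrary.*
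3. *Let $S$ be the unique minimizer of*
$$J(S)=\int_{\mathbb S^2}\frac{m(\theta)}{(\theta\cdot S\theta)^{3/2}}\,{\rm d}\theta$$
*among symmetric positive-definite tensors with $K:S=3a$. As $t\downarrow t_0$, the set $(E(t)-x_0)/\sqrt{t-t_0}$ is the image of the ellipsoid $D=\{z\cdot S^{-1}z<1\}$ under diffeomorphisms converging to the identity in $W^{2,4}$. Moreover, $\zeta$ converges uniformly on $E(t)$ to $\zeta_0=4\pi a/(J(S)\sqrt{\det S})$.*

*If instead $m(\xi)<0$ for some $\xi$, there is no regular solution on $[0,t_0+\tau]$ for any $\tau>0$.*

The second result needs no assumption on where or how often the body yields.

**Theorem 4.3 (Global existence for large hardening).** *Assume (A1) with $P_0=I$ and $d^e(\cdot,0)\geq0$. Replace $W_p$ by $\kappa W_p$, where $\partial W_p(I)=0$. Assume that $\mathbb H=\partial^2W_p(I)$ satisfies, for some $c_0>0$,*
$$\partial_Nf:\mathbb H\,\partial_Ng>c_0|\partial_Nf|\,|\partial_Ng|\qquad\text{at all }(I,N)\text{ with }f(I,N)=0.\tag{4.3}$$
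*Let $\alpha\in(0,1)$. For all sufficiently large $\kappa$ there is a strong solution on the whole of $[0,T]$ with $\nabla y,P\in C^\alpha(\overline\Omega;W^{1,1}(0,T))$.*

## 5. Linear theory

### 5.1. Elastic equilibria

Let $\mathbb A^e(t)=\mathbb A(Z^e(\cdot,t))$. For a coefficient field $\mathbb C$ uniformly close to $\mathbb A^e(t)$, we set $\mathcal G_{\mathbb C}h=\nabla u$, where $u=0$ on $\Gamma_D$ and
$$\int_\Omega(\mathbb C\nabla u+h):\nabla\eta\,{\rm d}x=0\qquad\text{for all }\eta\text{ vanishing on }\Gamma_D.$$
By (A1) and classical elliptic theory [1, 12], $\mathcal G_{\mathbb A^e(t)}$ is bounded on $L^r(\Omega)$, $W^{1,r}(\Omega)$, and $C^\alpha(\overline\Omega)$ for $1<r<\infty$, and depends smoothly on $t$. By a Neumann series, $\mathcal G_{\mathbb C}$ is bounded on $L^r$ for $r\in\{4/3,2,4\}$ and is a Lipschitz function of $\mathbb C\in L^\infty$.

A state $Z$ solves (4.1) if and only if
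$$F-F^e=\mathcal G_{\mathbb A^e}\big(\Pi(Z)-\Pi(Z^e)-\mathbb A^e(F-F^e)\big).\tag{5.1}$$
If $Z,\tilde Z$ are two solutions of (4.1) uniformly close to $Z^e(\cdot,t)$, the mean-value formula gives
$$\|\tilde F-F\|_r\le C\|\tilde P-P\|_r,\qquad r\in\{4/3,2,4\}.\tag{5.2}$$
By (5.2) and continuity, every strong solution coincides with the elastic branch up to time $t_0$.

From now until the end of Section 7, we translate so that $(x_0,t_0)=(0,0)$. A subscript $0$ on $\mathbb A,B,Q,H,G$ denotes evaluation at $Z_0$. The tensor $\mathbb A_0$ is strongly elliptic by (A1). Let $\mathcal G$ be the analogue of $\mathcal G_{\mathbb C}$ on $\mathbb R^3$ with constant coefficient $\mathbb A_0$. It is a Calderón–Zygmund operator, and
$$M\ell:=H_0\ell+Q_0:\mathcal G(B_0\ell)\tag{5.3}$$
is the Fourier multiplier with symbol $m$. In particular, $M$ is self-adjoint and commutes with derivatives and dilations. Except in Section 7.2, we assume $m>0$, so that $M$ is coercive on $L^2$.

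**Lemma 5.1 (Localization).** *If $h$ is supported in $\mathcal B_s$, $s$ is small, and $r\in\{4/3,2,4\}$, then*
$$\|\mathcal G_{\mathbb C}h-\mathcal Gh\|_{L^r(\Omega)}\le C\big(s^{1/4}+\|\mathbb C-\mathbb A^e(0)\|_\infty\big)\|h\|_r .$$

*Proof.* Write $\mathcal Gh=\nabla u$, where $|\nabla^ku(x)|\le C\|h\|_1|x|^{-2-k}$ for $|x|\ge2s$. Cutting off $u$ near $\partial\Omega$ and subtracting the two equations bounds the left-hand side by $C\|(\mathbb C-\mathbb A_0)\mathcal Gh\|_r+C\|h\|_1$. We have $\|h\|_1\le Cs^{3/r'}\|h\|_r$ with $3/r'\ge3/4$. In $\mathcal B_{\sqrt s}$ we use $|\mathbb A^e(0)-\mathbb A_0|\le C\sqrt s$. Outside this ball, the decay estimate bounds the $L^r$ norm of $\mathcal Gh$ by $Cs^{3/(2r')}\|h\|_r$. ∎

### 5.2. The ellipsoid

Let $\rho(z)=z\cdot S^{-1}z$ and $\ell_0=(1-\rho)_+$.

**Lemma 5.2 (Model solution).** *The minimizer $S$ exists and is unique. The function $d_0(z)=\zeta_0M\ell_0(z)+z\cdot Kz-a$ vanishes in $D$ and satisfies $d_0\ge c(\rho-1)$ outside $D$.*

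*Proof.* The function $J$ is strictly convex on a bounded convex set. By Fatou's lemma, it blows up as $S$ becomes singular. Hence it has a unique minimizer. Set
$$\sigma(\theta)=(\theta\cdot S\theta)^{1/2},\qquad {\rm d}\mu=\frac a{J(S)}\,m\,\sigma^{-3}\,{\rm d}\theta .$$
The Euler–Lagrange equation says that $\int\sigma^{-2}\theta\otimes\theta\,{\rm d}\mu$ is a multiple of $K$. Contracting with $S$ identifies the factor, and we find
$$\mu(\mathbb S^2)=a,\qquad3\int_{\mathbb S^2}\frac{\theta\otimes\theta}{\sigma^2}\,{\rm d}\mu=K.\tag{5.4}$$

The integral of $\ell_0$ over the plane $\{z\cdot\theta=r\}$ is
$$I(\theta,r)=\frac{\pi\sqrt{\det S}}{2\sigma}\Big(1-\frac{r^2}{\sigma^2}\Big)_+^2 .$$
As $m$ is even, the Fourier slice theorem and Radon inversion [14] give
$$M\ell_0(z)=-\frac1{8\pi^2}\int_{\mathbb S^2}m(\theta)\,\partial_r^2I(\theta,z\cdot\theta)\,{\rm d}\theta .$$
Thus $\zeta_0M\ell_0(z)$ is the integral of $1-3(z\cdot\theta)^2/\sigma^2$ over $\{|z\cdot\theta|<\sigma\}$ with respect to $\mu$. By (5.4),
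$$d_0(z)=\int_{\{|z\cdot\theta|\ge\sigma\}}\Big(3\frac{(z\cdot\theta)^2}{\sigma^2}-1\Big)\,{\rm d}\mu .$$
This vanishes in $D$. Outside $D$, we change variables to $S^{1/2}\theta/\sigma$, which turns $\mu$ into a measure comparable to the surface measure. The integral is then at least $c\rho(1-\rho^{-3/2})\ge c(\rho-1)$. ∎

Multiplying $g$ by a positive constant only rescales $\zeta$, so we assume $\zeta_0=1$. We set $X^k=W^{k,4}(D)$ and $M_D\ell=(M\ell)|_D$.

### 5.3. Perturbed plastic zones

We extend $v\in X^2$ to a function supported in $2D$, by a linear operator bounded on both $X^1$ and $X^2$. For small $v$, the map $\Phi_v(z)=\sqrt{1+v(z)}\,z$ is a diffeomorphism of $\mathbb R^3$. Define
$$\omega_v=1+v\circ\Phi_v^{-1}-\rho,\qquad\ell_v=(\omega_v)_+ .$$
Since $\omega_v\circ\Phi_v=(1+v)(1-\rho)$, we have $\{\ell_v>0\}=\Phi_v(D)$.

Let $Y_v(\mathcal O)$ be the space of functions on $\mathcal O$ which are $W^{1,4}$ on each side of $\Phi_v(\partial D)$, and let $Y_v=Y_v(\mathbb R^3)$. The next lemma is proved in the Appendix.

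**Lemma 5.3 (Transmission).** *The operator $\mathcal G$ is bounded on $Y_0$, and $M_D$ is an isomorphism of each of the spaces $X^1$, $X^2$, and $L^{4/3}(D)$.*

**Lemma 5.4 (Perturbation).** *The following hold for small $v\in X^2$.*

(a) *The operator $\mathcal G_vh=(\mathcal G(h\circ\Phi_v^{-1}))\circ\Phi_v$ is bounded on $Y_0$ and on $L^{4/3}$, and depends smoothly on $v$ in both operator norms. The same holds for the analogous operator $M_v$.*

(b) *Let $2D\subset\mathcal B_R$ and let $\mathbb C-\mathbb A_0$ be small in $W^{1,4}(\mathcal B_{2R})$. If $u\in W^{1,4}(\mathcal B_{2R})$ solves ${\rm div}(\mathbb C\nabla u+h)=0$, then*
$$\|\nabla u\|_{Y_v(\mathcal B_R)}\le C_R\big(\|h\|_{Y_v(\mathcal B_{2R})}+\|\nabla u\|_{L^4(\mathcal B_{2R})}\big).$$

(c) *The map $\mathcal F(v)=\big((M\ell_v+z\cdot Kz-a)\circ\Phi_v\big)|_D$ is a diffeomorphism between neighborhoods of $0$ in $X^2$, with $\mathcal F(0)=0$. Its inverse is Lipschitz for both the $X^2$ norm and the $X^1$ norm.*

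*Proof.* (a) Let $\mathcal G(h\circ\Phi_v^{-1})=\nabla u$ and $w=u\circ\Phi_v$. Piola's identity gives
$${\rm div}(\mathbb A_v\nabla w+h\,{\rm cof}\nabla\Phi_v)=0,\qquad \mathbb A_v\Xi:=\mathbb A_0\big(\Xi(\nabla\Phi_v)^{-1}\big)\,{\rm cof}\nabla\Phi_v .$$
The field $\mathbb A_v-\mathbb A_0\in W^{1,4}(\mathbb R^3)$ is smooth in $v$ and vanishes at $v=0$. By Lemma 5.3, we can solve
$$\nabla w=\mathcal G\big((\mathbb A_v-\mathbb A_0)\nabla w+h\,{\rm cof}\nabla\Phi_v\big)$$
by a Neumann series in either space. Finally, $\mathcal G_vh=\nabla w\,(\nabla\Phi_v)^{-1}$.

(b) Subtract the mean from $u$, and take $\chi\in C_c^\infty(\mathcal B_{2R})$ equal to $1$ on $\mathcal B_R$. Then ${\rm div}(\mathbb C\nabla(\chi u)+\tilde h)=0$ in $\mathbb R^3$, where
$$\tilde h=\chi h-\mathbb C(u\otimes\nabla\chi)-\nabla\Delta^{-1}\big((\mathbb C\nabla u+h)\nabla\chi\big).$$
The $Y_v$ norm of $\tilde h$ is bounded by the right-hand side of the claim. Extend $\mathbb C-\mathbb A_0$ to a small element of $W^{1,4}(\mathbb R^3)$. By (a), the Neumann series for $\nabla(\chi u)$ converges both in $L^4$ and in $Y_v$.

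(c) We have
$$(\nabla M\ell_v)\circ\Phi_v=M_v\big((\nabla\ell_v)\circ\Phi_v\big),\qquad(\nabla\ell_v)\circ\Phi_v=1_D(\nabla\Phi_v)^{-\top}\nabla\big((1+v)(1-\rho)\big).$$
By (a), $(M\ell_v)\circ\Phi_v$ and its gradient are smooth functions of $v$ with values in $Y_0$. Hence $\mathcal F$ is smooth into $X^2$, and $\mathcal F(0)=0$ by Lemma 5.2. With $e_v=(\nabla\Phi_v)^{-1}z/(2\sqrt{1+v})$, the chain rule gives
$$\mathcal F'(v)\eta=M_v\big(1_D(1-e_v\cdot\nabla v)\eta\big)+(e_v\cdot\nabla\mathcal F(v))\,\eta\qquad\text{in }D.$$
Thus $\mathcal F'(0)=M_D$, and $\mathcal F'(v)-M_D$ has norm $O(\|v\|_{X^2})$ also as an operator on $X^1$. Lemma 5.3 and the inverse function theorem conclude the proof. ∎

## 6. Proof of Theorem 4.2: existence and shape

Throughout this section $0<t\le\tau$, $s=t^{1/2}$, and $\varepsilon=t^{1/16}$. We fix a large $R$ with $2D\subset\mathcal B_R$, to be specified in Section 6.5, and then take $\tau$ small.

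### 6.1. Trial evolutions

For $k:(0,\tau]\to X^2$ locally Lipschitz with values in $X^1$, set
$$[k]_t=\|k(t)\|_{X^2}+t\|\dot k(t)\|_{X^1}.$$
Let $\mathcal K$ be the set of pairs $(v,q)$ of such maps, with $v$ scalar and $q$ tensor-valued, such that
$$q=0\ \text{ on }\partial D,\qquad[v]_t\le\varepsilon,\qquad[q]_t\le\varepsilon^2\qquad\text{for a.e. }t.$$
This set is convex. It is compact for locally uniform convergence on $(0,\tau]$ with values in $C^1(\overline D)$.

Given $(v,q)\in\mathcal K$, let
$$\Psi_t=s\Phi_{v(t)},\qquad\omega(x,t)=t\,\omega_{v(t)}(x/s),\qquad\Lambda=\omega_+,\qquad\zeta=\dot\Lambda,\qquad E(t)=\Psi_t(D).$$
For $h=h(x,t)$ we write $h^\sharp=h(\Psi_t(\cdot),t)|_D$. The field $\beta=t(\nabla\Psi_t)^{-1}\partial_t\Psi_t$ is bounded in $W^{1,4}(2D)$, and $\partial_t(h^\sharp)=(\dot h)^\sharp+t^{-1}\beta\cdot\nabla h^\sharp$. Therefore
$$[h^\sharp/t]_t\quad\text{is equivalent to}\quad t^{-1}\|h^\sharp\|_{X^2}+\|(\dot h)^\sharp\|_{X^1}.\tag{6.1}$$
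Likewise $\dot\omega\circ\Psi_t=1+v+t\dot v-\beta\cdot\nabla v$, so that
$$\|\zeta^\sharp-1\|_{X^1}+\|\dot\omega-1\|_\infty\le C\varepsilon,\qquad\tfrac12\le\dot\omega\le\tfrac32.\tag{6.2}$$
In particular $E(t)$ increases with $t$. The time $\vartheta(x)$ defined by $\omega(x,\vartheta(x))=0$ is Lipschitz on $E(t)$, with $|\nabla\vartheta|\le Cs$.

The trial plastic strain is
$$P=P_0+\Lambda G_0+p,\qquad\text{where } p^\sharp=tq\text{ and }p=0\text{ outside }E(t).$$
It is Lipschitz in space and time, with $|P-P_0|\le Ct$ and $|\nabla(P-P_0)|\le Cs$. The contraction principle applied to (5.1) in $W^{1,4}(\Omega)$ gives a solution $F=\nabla y$ of (4.1) with
$$\|F-F^e\|_{W^{1,4}}\le C\|P-P_0\|_{W^{1,4}}.\tag{6.3}$$
Subtracting the equations at two times shows that $F$ is Lipschitz in time with values in $L^4$.

### 6.2. The elastic response

Write $\hat h(z)=h(sz,t)$ for $z\in\Omega_s=\Omega/s$, and set
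$$U=\frac{\hat F-\hat F^e}t,\qquad\Theta=\frac{\hat P-\hat P_0}t,\qquad V=\widehat{\dot F}-\widehat{\dot F^e},$$
$$U^0=-\mathcal G(B_0\ell_v),\qquad V^0=-\mathcal G(B_0\hat\zeta).$$

**Lemma 6.1.** *We have $|Z-Z^e|\le Ct$, with $C$ independent of $R$. The state $Z$ is uniformly Lipschitz on $\overline\Omega\times[0,\tau]$. Moreover,*
$$\|U-U^0\|_{Y_v(\mathcal B_R)}+\|\nabla(U-U^0)\|_{Y_v(\mathcal B_R)}+\|V-V^0\|_{Y_v(\mathcal B_R)}\le C\varepsilon^2 .\tag{6.4}$$

*Proof.* After rescaling, (5.2) and (6.3) bound $U$ in $W^{1,4}(\Omega_s)$, and hence in $L^\infty$. This proves the first claim.

Apply the mean-value formula to ${\rm div}(\Pi(Z)-\Pi(Z^e))=0$, and also differentiate this equation in time. We see that each of $U$ and $V$ has the form $\mathcal G_{\mathbb C}(h^0+h^1)$, with the operator rescaled to $\Omega_s$. Here:

- $h^0=-B_0\ell_v$ for $U$, and $h^0=-B_0\hat\zeta$ for $V$;
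- $\|h^1\|_{Y_v(\Omega_s)}\le C\varepsilon^2$, by the bound on $q$ and (6.1);
- $\mathbb C$ differs from the rescaled $\mathbb A^e(0)$ by $O(t)$ in $L^\infty$, and from $\mathbb A_0$ by $O(s)$ in $W^{1,4}(\mathcal B_{4R})$.

For $V$, the source $h^1$ includes $(\mathbb A(Z)-\mathbb A(Z^e))\dot F^e$, which is $O(t)$ in $W^{1,4}(\Omega_s)$.

By Lemma 5.1, $U-U^0$ and $V-V^0$ are $O(\varepsilon^2)$ in $L^4(\Omega_s)$. Each is a gradient $\nabla w$ solving
$${\rm div}\big(\mathbb C\nabla w+h^1+(\mathbb C-\mathbb A_0)\mathcal Gh^0\big)=0.$$
Lemma 5.4(b) shows that both are $O(\varepsilon^2)$ in $Y_v(\mathcal B_{2R})$. As $U-U^0\in W^{1,4}$, it follows that $\nabla(U-U^0)=O(\varepsilon^2)$ in $L^4(\mathcal B_{2R})$.

Differentiating the equilibrium equation in space gives
$${\rm div}\Big(\mathbb A(\hat Z)\partial_kU+\partial_P\Pi(\hat Z)\partial_k\Theta+s^{-1}\big(\partial\Pi(\hat Z)-\partial\Pi(\hat Z^e)\big)\widehat{\partial_kZ^e}\Big)=0 .$$
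The last two terms add up to $-B_0\partial_k\ell_v+O(\varepsilon^2)$ in $Y_v(\mathcal B_{2R})$. Since $\partial_kU^0=-\mathcal G(B_0\partial_k\ell_v)$ is bounded in $Y_v$, Lemma 5.4(b) applies again and gives (6.4).

In particular, $\nabla U$ and $V$ are bounded in $\mathcal B_R$. Away from the plastic zone we have $P=P_0$. There, the standard local estimates for elliptic systems on unit balls of $\Omega_s$, up to the boundary, turn the bounds on $U$ in $W^{1,4}$ and on $V$ in $L^4$ into uniform bounds on $\nabla U$ and $V$. Hence $Z$ is uniformly Lipschitz. ∎

Define the remainder
$$\mathcal R=d(Z)-M\Lambda-x\cdot Kx+at .$$
By (A2), $\hat d^e/t=z\cdot Kz-a+O(s)$ in $C^2(\mathcal B_R)$. We Taylor expand $d(Z)-d(Z^e)$ and $\dot d=\partial_Pd:\dot P-Q:\dot F$, and use (5.3) and (6.4). This gives
$$\|\hat{\mathcal R}/t\|_{Y_v(\mathcal B_R)}+\|\nabla\hat{\mathcal R}/t\|_{Y_v(\mathcal B_R)}+\|\widehat{\dot{\mathcal R}}\|_{Y_v(\mathcal B_R)}\le C\varepsilon^2.\tag{6.5}$$
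By (6.1), we conclude that
$$d(Z)^\sharp/t=\mathcal F(v)+\mathcal R^\sharp/t,\qquad[\mathcal R^\sharp/t]_t\le C\varepsilon^2.\tag{6.6}$$

### 6.3. The history term

Let $\gamma=G(Z)-G_0$ and $\tilde p=\int_0^t\zeta\gamma\,{\rm d}t'$. We claim that
$$[\tilde p^\sharp/t]_t\le Cs.\tag{6.7}$$
Write $|h|_t=t^{-3/8}\|h\|_{L^4(E(t))}$. By Lemma 6.1 and (6.2), on $E(t)$ we have
$$|\gamma|+|\nabla\Lambda|\le Cs,\qquad|\nabla\gamma|+|\dot\gamma|\le C,$$
$$|\nabla^2\gamma|_t+|\nabla^2\Lambda|_t\le C,\qquad|\nabla\dot\gamma|_t+|\nabla\zeta|_t\le C/s .$$
Thus $|\tilde p|\le Cs^3$ and $\|(\zeta\gamma)^\sharp\|_{X^1}\le Cs$.

Since $\gamma$ and $\Lambda$ are Lipschitz, the identity $\nabla(\gamma\dot\Lambda)-\partial_t(\gamma\nabla\Lambda)=\zeta\nabla\gamma-\dot\gamma\nabla\Lambda=:k$ holds in distributions. Consequently
$$\nabla\tilde p=\gamma\nabla\Lambda+\int_{\vartheta(x)}^tk\,{\rm d}t'\qquad\text{in }E(t),$$
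and $|\nabla\tilde p|\le Cs^2$.

Extend $k(\cdot,t')$ from $E(t')$ to $\mathbb R^3$ with $\|k\|_\infty\le C$ and $\|\nabla k\|_4\le C(t')^{-1/8}$. Taking difference quotients in the last formula yields
$$|\nabla^2\tilde p|_t\le Cs+C\sup_{E(t)}|\nabla\vartheta|+Ct^{-3/8}\int_0^t(t')^{-1/8}\,{\rm d}t'\le Cs .$$
Together with (6.1), these bounds prove (6.7).

### 6.4. The fixed point

Define
$$\tilde v=\mathcal F^{-1}(-\mathcal R^\sharp/t),\qquad\tilde q=\tilde p^\sharp/t .$$
By Lemma 5.4(c), (6.6), and (6.7), we have $[\tilde v]_t\le C\varepsilon^2\le\varepsilon$ and $[\tilde q]_t\le Cs\le\varepsilon^2$ for small $\tau$. Also $\tilde q=0$ on $\partial D$. Hence $(v,q)\mapsto(\tilde v,\tilde q)$ maps $\mathcal K$ into itself.

This map is continuous. Indeed, if $(v_n,q_n)\to(v,q)$, then $\Lambda_n\to\Lambda$ and $P_n\to P$ uniformly, and $\zeta_n\to\zeta$ weakly$^*$ in $L^\infty$. By (5.2) and Lemma 6.1, $F_n\to F$ uniformly. Thus $\mathcal R_n$ and $\tilde p_n$ converge in distributions to $\mathcal R$ and $\tilde p$. The uniform bounds and the compactness of $\mathcal K$ then give $(\tilde v_n,\tilde q_n)\to(\tilde v,\tilde q)$.

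The Schauder–Tychonoff theorem provides a fixed point. For it, $p=\tilde p$ means $\dot P=\zeta G(Z)$, and (6.6) gives $d(Z)=0$ in $E(t)$.

### 6.5. The yield condition

It remains to check that $d(Z)>0$ outside $\overline{E(t)}$. Fix a small $r_0>0$. Outside $\mathcal B_{r_0}$, positivity follows from (A2) and continuity, for small $\tau$.

For $Rs\le|x|\le r_0$, Lemma 6.1 gives $d(Z)\ge c|x|^2-Ct$ with constants independent of $R$. We choose $R$ so large that the right-hand side is at least $c|x|^2/2$.

In $\mathcal B_R$, the function $t^{-1}d(Z)\circ\Psi_t-d_0$ vanishes on $D$. Its gradient is $O(\varepsilon)$ in $L^\infty$, by (6.5) and Lemma 5.4(a). Lemma 5.2 then gives $t^{-1}d(Z)\circ\Psi_t\ge c(\rho-1)_+$. Altogether,
$$d(Z)\ge c\,\omega_-\quad\text{in }\mathcal B_{r_0}\times(0,\tau],\qquad d(Z)>0\quad\text{outside }\mathcal B_{r_0}.\tag{6.8}$$

We have constructed a strong solution. It is regular and Lipschitz by (6.2) and Lemma 6.1. Assertion 3 follows from $[v]_t\le\varepsilon$ and (6.2). ∎

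## 7. Proof of Theorem 4.2: uniqueness and necessity

### 7.1. Uniqueness

Let $\mathcal B=\mathcal B_{r_0}$. For a state field $\bar Z$ uniformly close to $Z^e(\cdot,0)$, we define on $\mathcal B$, with all coefficients evaluated at $\bar Z$,
$$\mathcal N_{\bar Z}h=\partial_Pd:h-Q:\mathcal G_{\mathbb A}(\partial_P\Pi\,h),\qquad\mathcal M_{\bar Z}u=\mathcal N_{\bar Z}(Gu)=Hu+Q:\mathcal G_{\mathbb A}(Bu).$$
By Lemma 5.1, we may assume that $r_0$ and $\tau$ were chosen so small that
$$\langle\mathcal M_{\bar Z}u,u\rangle\ge c\|u\|_2^2\qquad\text{for all }u\in L^2(\mathcal B),\tag{7.1}$$
for all $\bar Z$ in a fixed uniform neighborhood of the solution $Z$ of Section 6.

We abbreviate $\mathcal M=\mathcal M_{Z(t)}$ and $\mathcal N=\mathcal N_{Z(t)}$. Both are Lipschitz in $t$ as operators on $L^2$. After pulling back by $\Psi_t$, the restriction of $\mathcal M$ to $E(t)$ is close to $M_D$ on $L^{4/3}$, by Lemmas 5.1 and 5.4(a). Lemma 5.3 thus gives
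$$\|u\|_{L^{4/3}(E(t))}\le C\|\mathcal Mu\|_{L^{4/3}(E(t))}+C\|u\|_{L^{4/3}(\mathcal B\setminus E(t))}.\tag{7.2}$$

The next lemma shows that nonassociativity is of lower order.

**Lemma 7.1 (Symmetry).** $\|(\mathcal M-\mathcal M^*)u\|_{L^2(\mathcal B)}\le C\|u\|_{4/3}$.

*Proof.* Since $\mathbb A$ is a Hessian, $\mathcal G_{\mathbb A}$ is self-adjoint. Hence $\mathcal M^*$ is obtained from $\mathcal M$ by exchanging $B$ and $Q$.

Let $u\in C_c^\infty(\mathcal B)$ and $\nabla\phi=\mathcal G_{\mathbb A}(Bu)$. Fix $x\in\mathcal B$, cut off $\phi$ outside $2\mathcal B$, and freeze the coefficients at $x$. This produces the source $(\mathbb A-\mathbb A(Z(x)))\nabla\phi+(B-B(Z(x)))u$. As $Z$ is Lipschitz, its size at $x'$ is at most $C|x-x'|(|\nabla\phi|+|u|)$. The cutoff terms are supported away from $\mathcal B$. Denoting by $M_x$ the multiplier with symbol $m(Z(x);\cdot)$, we obtain
$$|\mathcal Mu(x)-M_xu(x)|\le C\int_\Omega\frac{|\nabla\phi(x')|+|u(x')|}{|x-x'|^2}\,{\rm d}x'+C\|u\|_{4/3}.$$
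By the Hardy–Littlewood–Sobolev inequality, the right-hand side is bounded in $L^2(\mathcal B)$ by $C\|u\|_{4/3}$. The same argument applies to $\mathcal M^*$, with the *same* $M_x$ by (3.1). Subtracting the two proves the claim. ∎

Let $(\tilde y,\tilde P,\tilde\zeta)$ be a second solution as in assertion 2, coinciding with $(y,P,\zeta)$ up to a time $t_1\in[0,\tau)$. It suffices to show that they coincide on a short interval $I=(t_1,t_2)$. Constants may now depend on the second solution, but not on $|I|$. Set
$$d=d(Z),\quad\tilde d=d(\tilde Z),\quad u=\tilde\Lambda-\Lambda,\quad w=\tilde d-d,\quad\delta Z=\tilde Z-Z,\quad\delta P=\tilde P-P .$$
By continuity and (6.8), $\|\delta Z\|_\infty$ is small on $I$, and $u$ and $\delta P$ are supported in $\mathcal B$. As in Section 6.1, $\tilde Z$ is Lipschitz in time with values in $L^2$.

Write $\delta P=G(Z)u+h$. Then $\dot h=\tilde\zeta\,(G(\tilde Z)-G(Z))-u\,\partial_tG(Z)$. By (5.2) and Gronwall's lemma, for $r=4/3$ and $r=2$,
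$$\|h(t)\|_r\le C\int_{t_1}^t\|u\|_r\,{\rm d}t',\qquad\|\dot h\|_r+\|\delta Z\|_r\le C(\|u\|_r+\|h\|_r).\tag{7.3}$$
Linearizing the equilibrium equation and the function $d$ at $Z$ gives
$$w=\mathcal Mu+\mathcal Nh+e\qquad\text{in }\mathcal B,\tag{7.4}$$
where the quadratic remainder $e$ satisfies
$$\|e\|_{4/3}\le C\|\delta Z\|_\infty\|\delta Z\|_{4/3},\qquad\|e\|_2\le C\|\delta P\|_4^2\le C\|\delta P\|_{4/3}.\tag{7.5}$$
The last step uses the interpolation inequality $\|\delta P\|_4^2\le C\|\delta P\|_{4/3}\|\delta P\|_{C^{3/4}}$.

We now estimate the quantities
$$\mathcal E=\sup_I\|u\|_2^2+\int_I\!\int_{\mathcal B}(\tilde\zeta d+\zeta\tilde d),\qquad\mathcal A=\int_I\|u\|_{4/3}^2,\qquad\mathcal J=\int_I\|\dot u\|_2^2 .$$

*Step 1: the energy estimate.* Complementarity gives $\dot u\,w=-\tilde\zeta d-\zeta\tilde d$. We multiply (7.4) by $\dot u$ and integrate. The symmetric part of $\mathcal M$ contributes $\frac12\langle\mathcal Mu,u\rangle$, up to $O(|I|\mathcal E)$. After an integration by parts in time, the term $\mathcal Nh$ contributes $O(|I|\mathcal E)$ by (7.3). The antisymmetric part of $\mathcal M$ and the remainder $e$ are controlled by Lemma 7.1 and (7.5). By (7.1), for small $|I|$,
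$$\mathcal E\le C\,\mathcal A^{1/2}\mathcal J^{1/2}.\tag{7.6}$$

*Step 2: the bound on $\mathcal A$.* Let $\Upsilon=\tilde d$ in $E(t)$ and $\Upsilon=\tilde\Lambda$ in $\mathcal B\setminus E(t)$. Thus $\Upsilon=w$ in $E(t)$ and $\Upsilon=u$ outside, so that $\|\Upsilon\|_2\le C\mathcal E^{1/2}$.

In $E(t)$ we have $\tilde d\le2\zeta\tilde d$. By (6.2) and (6.8), a point $x$ stays outside the plastic zone after time $t'$ for a duration of at most $2\omega_-(x,t')\le Cd(x,t')$. Fubini's theorem therefore gives
$$\int_I\!\int_{\mathcal B\setminus E(t)}\tilde\Lambda\le C\int_I\!\int_{\mathcal B}\tilde\zeta d .$$
Hence $\int_I\|\Upsilon\|_1\le C\mathcal E$.

We insert (7.4) into (7.2) and absorb the contributions of $h$ and $e$ by (7.3) and (7.5). This yields
$$\mathcal A\le C\int_I\|\Upsilon\|_{4/3}^2\le C\int_I\|\Upsilon\|_1\|\Upsilon\|_2\le C\mathcal E^{3/2}.\tag{7.7}$$

*Step 3: the bound on $\mathcal J$.* Subtract the time-differentiated equations of the two solutions. Since $\dot Z$ and $\zeta$ are bounded, we find that $\dot w-\mathcal M_{\tilde Z}\dot u$ is $O(\|\delta Z\|_2)$ in $L^2(\mathcal B)$. By (7.1),
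$$c_1\mathcal J\le\int_I\!\int_{\mathcal B}\dot u\,\dot w+C\mathcal E,\qquad\int_I\|\dot w\|_{L^2(\mathcal B)}^2\le C_1\mathcal J+C\mathcal E,\tag{7.8}$$
where $c_1,C_1$ depend neither on the second solution nor on $\tau$. Since $\zeta\dot d=\tilde\zeta\,\partial_t\tilde d=0$ almost everywhere, we have
$$\dot u\,\dot w=-\tilde\zeta\dot d-\zeta\,\partial_t\tilde d .$$

For $\delta>0$, let $L=\{|\omega|<\delta\}\cap(\mathcal B\times I)$ and $\chi=\min\{1,\omega_+/\delta\}$. By (6.2), $|L|\le\eta\delta$, where
$$\eta:=4\,\big|\{x:|\omega(x,t_1)|<\delta+2|I|\}\big|\to0\qquad\text{as }\delta,|I|\to0.$$
Here $\omega(x,0)=-\rho(x)$. We estimate the two terms of $\dot u\,\dot w$ separately.

- The term $\tilde\zeta\dot d$ is bounded on $L$ and vanishes on $\{\omega>0\}$. On $\{\omega\le-\delta\}$ it is at most $C\tilde\zeta d/\delta$ in modulus, by (6.8). It contributes at most $C(\eta\delta+\mathcal E/\delta)$.
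- Write $-\zeta\,\partial_t\tilde d=-\chi\,\partial_t\tilde d+(\chi-\zeta)\partial_t\tilde d$. We have $\chi\tilde d=0$ at $t_1$, $\chi\tilde d\geq0$ at $t_2$, and $0\le\dot\chi\le\zeta/\delta$. Integrating by parts, the first piece contributes at most $\mathcal E/\delta$.
- The second piece lives on $\{\omega>0\}$, where $\partial_t\tilde d=\dot w$. On $L$ it contributes at most $C(\eta\delta)^{1/2}\|\dot w\|_{L^2(\mathcal B\times I)}$. Off $L$, we have $|\chi-\zeta|\le C_2\tau^{1/16}$, with $C_2$ from (6.2). Moreover, $\partial_t\tilde d=0$ a.e. on $\{\tilde d=0\}$, while $|\dot u|=\zeta\ge1/2$ where $\tilde d>0$. This part is therefore bounded by $2C_2\tau^{1/16}|\dot u||\dot w|$.

For $\tau$ small, independently of the second solution, (7.8) now gives
$$\mathcal J\le C(\eta\delta+\mathcal E/\delta+\mathcal E).\tag{7.9}$$

*Step 4: conclusion.* Suppose that $\mathcal E>0$ for arbitrarily short $I$, and choose $\delta=k\mathcal E^{1/2}$. By (7.6), (7.7), and (7.9),
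$$1\le C\big(\eta k+k^{-1}+\mathcal E^{1/2}\big).$$
Fix $k$ large and let $|I|\to0$, so that $\mathcal E$, $\delta$, and $\eta$ tend to zero. This is a contradiction. Hence $u=0$ on a short interval, and $\tilde Z=Z$ there by (7.3). ∎

### 7.2. Necessity

Consider a regular solution and a unit vector $\nu$. For small $t>0$, let $x$ maximize $x\cdot\nu$ on $\overline{E(t)}$. The outer normal at $x$ is $\nu$, and the inner limit of $\nabla\Lambda$ is $-k\nu$ with $k>0$. Denote by $[\![\cdot]\!]$ the inner limit minus the outer limit at $x$.

Since $\zeta\ge c$ in the plastic zone, a point $x'\in E(t)$ has been plastic for a time of at most $\Lambda(x',t)/c$. By the flow rule, $P-P_0=G(Z(x,t))\Lambda+o(\Lambda)$ as $x'\to x$. Hence $[\![\partial_\nu P]\!]=-kG$.

As $F$ is a continuous gradient, $[\![\partial_\nu F]\!]=\eta\otimes\nu$ for some vector $\eta$. Equilibrium on both sides gives $A(\nu)\eta+kB\nu=0$. Therefore
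$$[\![\partial_\nu d]\!]=-Q\nu\cdot\eta-kH=-k\,m(Z(x,t);\nu).$$
Since $d=0$ inside and $d\ge0$ outside, we obtain $m(Z(x,t);\nu)\ge0$.

Finally, $d(Z(x,t))=0$ and (A2) force $x\to0$ as $t\downarrow0$. Thus $m(Z_0;\nu)\ge0$ for every $\nu$. This concludes the proof of Theorem 4.2. ∎

## 8. Proof of Theorem 4.3: global existence

We return to the original time variable. The proof combines the Lipschitz continuity of hysteresis operators in $W^{1,1}(0,T)$, in the spirit of [6], with Schauder estimates for functions valued in that space.

### 8.1. The flow rule at a material point

Set $\delta=1/\kappa$, $P=I+\delta\xi$, and $N_e=-\partial_P(W_e(FP^{-1}))$. Then
$$N=N_e(F,I+\delta\xi)-\int_0^1\partial^2W_p(I+\theta\delta\xi)\,\xi\,{\rm d}\theta$$
is smooth in $(F,\xi,\delta)$ up to $\delta=0$. We regard $d$ and $G$ as functions of $(F,\xi)$. The flow rule becomes $\dot\xi=\lambda G$, with $\lambda=\kappa\zeta$.

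Let $\mathcal C\subset{\rm GL}^+(3)$ be a compact neighborhood of the range of $F^e$, and set
$$L=1+\sup_x\int_0^T|\dot F^e|\,{\rm d}t,\qquad C_1=1+c_0^{-1}\max_{\mathcal C}|\partial_FN_e(\cdot,I)| .$$
By (4.3) and compactness, there is $\eta>0$ with the following property. For small $\delta$, on $\mathcal C\times\{|\xi|\le C_1L\}$ and where $|d|\le2\eta$, the functions $d,G$ are smooth and
$$\bar H:=\partial_\xi d:G\ge c,\qquad|G|\,|\partial_Fd|\le C_1\bar H.$$
We truncate $d$ smoothly, keeping its sign and its values where $|d|\le\eta$, so that it is locally constant where $|d|\ge2\eta$. Set $\bar G=\chi(d)G/\bar H$, where $\chi\in C_c^\infty((-\eta,\eta);[0,1])$ and $\chi(0)=1$. All bounds below are uniform in $\delta$.

**Lemma 8.1.** *Let $F\in W^{1,1}(0,T;\mathcal C)$ satisfy $\|\dot F\|_1\le L$ and $d(F(0),0)\ge0$. The flow rule has a unique solution $\xi\in W^{1,1}$ with $\xi(0)=0$ and $|\xi|\le C_1L$. It satisfies $|\dot\xi|+\lambda\le C|\dot F|$, and $F\mapsto\xi$ is Lipschitz in $W^{1,1}$.*

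*Proof.* Given $\xi$ with $|\xi|\le C_1L$, define
$$\psi(t)=d(F(0),0)+\int_0^t\partial_Fd(F,\xi):\dot F,\qquad k(t)=\max_{[0,t]}\psi_-,$$
$$e=\psi+k,\qquad\tilde\xi(t)=\int_0^t\bar G(F,\xi)\,\dot k .$$
Then $e\ge0$, $e\dot k=0$, and $0\le\dot k\le|\dot\psi|$. Hence $|\dot{\tilde\xi}|\le C_1|\dot F|$ and $|\tilde\xi|\le C_1L$.

For two sets of data, distinguishing the cases $e_1>e_2$, $e_1<e_2$, and $e_1=e_2$ gives
$$|\dot k_1-\dot k_2|+\frac{\rm d}{{\rm d}t}|e_1-e_2|\le|\dot\psi_1-\dot\psi_2|\qquad\text{a.e.}$$
Consequently
$$\int_0^t|\dot{\tilde\xi}_1-\dot{\tilde\xi}_2|\le C\|F_1-F_2\|_{W^{1,1}}+C\int_0^t|\dot F_1|\,|\xi_1-\xi_2| .$$
Picard iteration and Gronwall's lemma give a unique fixed point, which is Lipschitz in $F$.

At the fixed point, $r=d(F,\xi)-e$ satisfies $r(0)=0$ and $\dot r=(\chi(r)-1)\dot k$. Thus $r=0$, and the flow rule holds with $\lambda=\dot k/\bar H$. Conversely, every solution is a fixed point, because $k$ is determined by the complementarity conditions. ∎

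### 8.2. A Schauder estimate

Let $\mathcal X=C^\alpha(\overline\Omega;W^{1,1}(0,T))$, which is a Banach algebra, and let $\mathcal G_t=\mathcal G_{\mathbb A^e(t)}$.

**Lemma 8.2.** *If $h\in\mathcal X$ is Lipschitz in time with values in $L^2(\Omega)$, then $t\mapsto\mathcal G_th(t)$ has $\mathcal X$ norm at most $C\|h\|_{\mathcal X}$.*

*Proof.* Take a partition $(t_i)$ and signs $\epsilon_i$, and let $\Delta_ih=h(t_i)-h(t_{i-1})$. Any partial sum of the terms $\epsilon_i\Delta_ih$ has $C^\alpha(\overline\Omega)$ norm at most $C\|h\|_{\mathcal X}$. Moreover,
$$\sum_i\epsilon_i\Delta_i(\mathcal G_th)=\sum_i\epsilon_i(\mathcal G_{t_i}-\mathcal G_{t_{i-1}})h(t_{i-1})+\mathcal G_0\sum_i\epsilon_i\Delta_ih+\int_0^T\dot{\mathcal G}_r\sum_{t_i>r}\epsilon_i\Delta_ih\,{\rm d}r .$$
The right-hand side is bounded in $C^\alpha(\overline\Omega)$ by $C\|h\|_{\mathcal X}$. Choosing the signs for each tensor entry and each point or pair of points gives the bound in $C^\alpha(\overline\Omega;BV(0,T))$.

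The function $\mathcal G_th(t)$ is Lipschitz with values in $L^2$, hence absolutely continuous in time for a.e. $x$. This extends to all $x$, since $W^{1,1}$ is closed in $BV$. ∎

### 8.3. The fixed point

For small $\eta_1>0$, let $\mathcal K$ be the set of $U\in\mathcal X$ with
$$U(\cdot,0)=0,\qquad\|U\|_{\mathcal X}\le\eta_1,\qquad\|U(t)-U(t')\|_2\le|t-t'| .$$
This set is convex and compact in $C(\overline\Omega\times[0,T])$. Closedness follows from the last argument in the proof of Lemma 8.2.

For $U\in\mathcal K$, apply Lemma 8.1 at each $x$ to $F=F^e+U$. We obtain $\xi$ with
$$\|\xi\|_{\mathcal X}+\|\dot\xi(t)\|_2+\|\lambda(t)\|_2\le C.$$
Define
$$\tilde U(t)=\mathcal G_t\big(\Pi(F^e+U,I+\delta\xi)-\Pi(F^e,I)-\mathbb A^eU\big).$$
By Taylor's formula and Lemma 8.2,
$$\|\tilde U\|_{\mathcal X}\le C(\eta_1^2+\delta),\qquad\|\partial_t\tilde U\|_2\le C(\eta_1+\delta).$$
Choosing first $\eta_1$ and then $\delta$ small, we have $\tilde U\in\mathcal K$.

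Let $U_n\to U$ in $\mathcal K$. Along a subsequence, $\xi_n$ converges uniformly and $\lambda_n$ converges weakly in $L^2$. The limit solves the flow rule for a.e. $x$, so it is the solution associated with $U$ by Lemma 8.1. Hence $U\mapsto\tilde U$ is continuous.

Schauder's theorem gives a fixed point, which solves (4.1) by (5.1). Since $F\in\mathcal C$, we also have $\det\nabla y>0$. ∎

## Appendix A. Proof of Lemma 5.3

For $\theta\in[0,1]$, set
$$\mathbb C_\theta=\mathbb A_0-\theta1_D\frac{B_0\otimes Q_0}{H_0},\qquad m_\theta=(1-\theta)H_0+\theta m>0 .$$
After flattening and reflecting across $\partial D$, the equation ${\rm div}(\mathbb C_\theta\nabla u+h)=0$ becomes a boundary-value problem for a doubled system. We use the theorem of Agmon, Douglis, and Nirenberg [1, Section 10]. If this problem is elliptic and satisfies the complementing condition, then for $k\geq1$ and $1<r<\infty$, solutions which are piecewise $W^{k+1,r}$ satisfy
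$$\|\nabla u\|_{W^{k,r}(2D\setminus\partial D)}\le C\big(\|h\|_{W^{k,r}(3D\setminus\partial D)}+\|\nabla u\|_{L^r(3D)}\big).\tag{A.1}$$

Ellipticity holds because the acoustic determinant in $D$ is $\det A(\xi)\,m_\theta(\xi)/H_0>0$. In three dimensions it is automatically proper.

To check the complementing condition, replace $D$ by a half-space $\{x\cdot\nu<0\}$. Let $u=e^{i\xi'\cdot x}\phi(x\cdot\nu)$ solve the homogeneous problem, where $0\neq\xi'\perp\nu$ and $\phi$ is continuous and decays exponentially. Set $\ell=1_{\{x\cdot\nu<0\}}Q_0:\nabla u/H_0$, so that ${\rm div}(\mathbb A_0\nabla u-\theta B_0\ell)=0$. Plancherel's theorem in the normal variable gives, up to a positive factor,
$$0=\int_{\mathbb R}(H_0\ell-Q_0:\nabla u)\,\bar\ell=\int_{\mathbb R}m_\theta(\xi'+\xi_3\nu)\,|\hat\ell(\xi_3)|^2\,{\rm d}\xi_3,$$
where the hat denotes the Fourier transform. Hence $\ell=0$, and then $u=0$. Thus (A.1) holds, uniformly in $\theta$.

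For $\theta=0$ the system is strongly elliptic, so piecewise smooth data give piecewise smooth solutions. By density, (A.1), and the Calderón–Zygmund estimates away from $\partial D$, the operator $\mathcal G$ is bounded on $W^{k,r}(\mathbb R^3\setminus\partial D)$. In particular, $M_\theta=(1-\theta)H_0+\theta M_D$ is bounded on $W^{k,r}(D)$.

Now let $r\ge4/3$, $\ell\in W^{k,r}(D)$, $\psi=M_\theta\ell$, and $\nabla u=-\mathcal G(B_0\ell)$. Then
$$\ell=\frac{\psi+\theta\,Q_0:\nabla u}{H_0}\ \text{ in }D,\qquad{\rm div}\Big(\mathbb C_\theta\nabla u-1_D\frac{B_0\psi}{H_0}\Big)=0 .$$
By (A.1) and Ehrling's lemma,
$$\|\ell\|_{W^{k,r}}\le C(\|\psi\|_{W^{k,r}}+\|\ell\|_2).$$
Coercivity gives $\|\ell\|_2\le C\|\psi\|_2\le C\|\psi\|_{W^{k,r}}$. As $M_0=H_0$ is invertible, the method of continuity shows that $M_D$ is an isomorphism of $W^{k,r}(D)$.

Finally, $M_D^{-1}$ is self-adjoint. It is therefore bounded on $(W^{1,4}(D))^*$ as well as on $W^{1,4/3}(D)$. The interpolation identity
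$$\big[(W^{1,4}(D))^*,\,W^{1,4/3}(D)\big]_{1/2}=L^{4/3}(D),$$
see [2], shows that it is bounded on $L^{4/3}(D)$. ∎
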